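\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\def\cA{\mathcal{A}}
\def\cV{\mathcal{V}}
\def\cF{\mathcal{F}}
\def\cM{\mathcal{M}}
\def\cH{\mathcal{H}}
\def\CC{\mathbb{C}}
\def\FF{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}

\title{Fibered line arrangements and complete multinets}
\author{Claude}
\date{Autonomous unpublished manuscript}
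\subjclass[2020]{Primary 32S22, 14N20, 14F35, 14C21; Secondary 32S65, 20J05}

\begin{document}

\begin{abstract}
We determine the line arrangements in $\PP^2$ whose complement is a fiber bundle over an affine curve. Apart from the supersolvable ones, they are the intermediate monomial arrangements and finitely many arrangements built on the $B_3$ and Hesse arrangements. The same list describes the arrangements whose group is an extension of one finitely generated free group by another. It also describes the aspherical arrangements whose group has a non-trivial finitely presented normal subgroup of infinite index. The main step classifies the complete multinets of Falk and Yuzvinsky: the examples that they found in 2007 are the only ones. This was previously known for $3$-nets.
\end{abstract}

\maketitle

\section{Introduction}

We work over $\CC$. A \emph{line arrangement} is a finite set $\cA$ of lines in $\PP^2$, not all of them through one point. Its complement is denoted by $U$, its group by $G=\pi_1(U)$, and an equation of a line $H$ by $\alpha_H$.

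\begin{dfn}[Fibered arrangement]
The arrangement $\cA$ is \emph{fibered} if there is a morphism from $U$ onto a smooth affine curve which is a locally trivial fibration, in the classical topology, with connected fibers.
\end{dfn}

A fibration is one of the few known ways of proving that $U$ is aspherical, and it exhibits $G$ as a semidirect product of free groups. This paper is concerned with the following question.

\begin{problem}[Fibering Problem]\label{pbm:fibering}
Determine the fibered line arrangements, and decide whether being fibered can be read from $G$.
\end{problem}

The basic examples are the \emph{supersolvable} arrangements, for which there is a point $p$ such that every intersection point lies on a line of $\cA$ through $p$. They are fibered by the projection from $p$ (see \cite{OT}). Non-linear fibrations were constructed by Brieskorn \cite{Br} and by Falk and Randell \cite{FR}. In order to study them systematically, Falk and Yuzvinsky introduced the following notion.

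\begin{dfn}[Complete multinet, {\cite[Sections 3 and 4]{FY}}]\label{dfn:multinet}
A \emph{$(k,d)$-multinet}, $k\geq3$, is a pencil of plane curves of degree $d$ with irreducible generic member, together with $k$ members which are unions of lines, possibly with multiplicities. It is a \emph{$k$-net} if there are $d^2$ distinct base points. After blowing up each base point once, the pencil becomes a morphism to $\PP^1$. The multinet is \emph{complete} if this morphism has no singular fibers other than the $k$ given ones.
\end{dfn}

\begin{exam}\label{ex:known}
Let $\omega$ be a primitive cube root of unity, and let $n\geq 2$. The Fermat, full monomial and Hesse arrangements are
\begin{gather*}
\cF_n:\ (x^n-y^n)(y^n-z^n)(z^n-x^n)=0,\qquad \cM_n=\cF_n\cup\{xyz=0\},\\
\cH:\ xyz\prod_{0\leq i,j\leq 2}(x+\omega^iy+\omega^jz)=0 .
\end{gather*}
Each of them supports a complete multinet, given by the pencil in Figure~\ref{fig:table}.
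\end{exam}

\begin{figure}[ht]
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|c|c|c|c|c|}
\hline
Pencil & Generators & $k$ & $d$ & Support & Lines that can be added\\\hline
Fermat & $x^n-y^n,\ y^n-z^n$ & $3$ & $n$ & $\cF_n$ & $xyz=0$\\\hline
Monomial & $x^n(y^n-z^n),\ y^n(z^n-x^n)$ & $3$ & $2n$ & $\cM_n$ & $x\pm y\pm z=0$ if $n=2$\\\hline
Hesse & $xyz,\ x^3+y^3+z^3$ & $4$ & $3$ & $\cH$ & $\cF_3$\\\hline
\end{tabular}
\caption{The complete multinets and their fibered extensions}\label{fig:table}
\end{figure}

Falk and Yuzvinsky report in \cite[Section 4]{FY} that they found no other non-linear example, which leaves the following question.

\begin{problem}[Complete Multinet Problem]\label{pbm:multinet}
Does Example~\ref{ex:known} contain all the complete multinets of degree $d\geq2$?
\end{problem}

To our knowledge, the best previous result on Problem~\ref{pbm:multinet} is the following.

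\begin{thm}[Bartz \cite{Ba}]
A complete $3$-net of degree $d\geq 2$ is projectively equivalent to the Fermat pencil.
\end{thm}

This does not cover multinets with multiple lines or multiple base points, nor those with $k\geq4$. We solve both problems in full.

\begin{thm}\label{thm:multinets}
Every complete multinet of degree $d\geq2$ is projectively equivalent to one of those in Figure~\ref{fig:table}.
\end{thm}

\begin{thm}\label{thm:main}
For a line arrangement $\cA$, the following are equivalent.
\begin{enumerate}
\item\label{m:fib} $\cA$ is fibered.
\item\label{m:ff} There is an exact sequence $1\to\FF_r\to G\to\FF_s\to1$, where $\FF_r$ and $\FF_s$ are free groups of finite rank.
\item\label{m:fp} $U$ is aspherical, and $G$ has a non-trivial finitely presented normal subgroup of infinite index.
\item\label{m:list} Either $\cA$ is supersolvable or, in suitable coordinates, one of the following holds:
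$$
\cF_n\subseteq\cA\subseteq\cM_n\ \ (n\geq2),\qquad
\cM_2\subseteq\cA\subseteq\cM_2\cup\{x\pm y\pm z=0\},\qquad
\cH\subseteq\cA\subseteq\cH\cup\cF_3 .
$$
\end{enumerate}
\end{thm}

In particular, being fibered depends only on $G$. It also depends only on the intersection lattice, and it implies that $\cA$ is free (Corollary~\ref{cor:free}).

\begin{rem}
Asphericity cannot be dropped from \eqref{m:fp}, since four generic lines have $G\cong\ZZ^3$. Note also that the quotient in \eqref{m:fp} may have torsion. For this reason we classify a larger class of pencils than complete multinets, in which multiple fibers are allowed and there may be fewer than three unions of lines. Only one further pencil appears, of degree $72$ (Theorem~\ref{thm:pencils}).
\end{rem}

The paper is organized as follows. Section~\ref{s:prelim} introduces complete pencils and states the results that we quote. In Section~\ref{s:groups} we obtain a complete pencil from a normal subgroup of $G$. There we use a theorem of Catanese \cite{Ca}, in the form given by Cogolludo-Agust\'in and Elduque \cite{CE}, and the method of descent from a finite cover of \cite{CE}.

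Section~\ref{s:inflection} studies the curve traced by the inflection points of the members of a complete pencil. The inflection divisor of a foliation is treated in \cite{Pe}, and Pereira and Yuzvinsky \cite{PY} used it to bound the number of unions of lines in a pencil. The new point here is that completeness forces this curve to be contracted by a natural rational self-map of $\PP^2$. It follows that the pencil is a Fermat pencil unless the curve is empty.

If it is empty, the pencil defines a reduced convex foliation in the sense of Mar\'in and Pereira \cite{MP}. This case is settled in Section~\ref{s:convex}, starting from a Hermitian argument due to de Borbon and Panov \cite{dBP}. No classification of convex foliations or of $4$-nets is assumed. Theorems~\ref{thm:multinets} and~\ref{thm:main} are deduced in Section~\ref{s:main}.

\section{Preliminaries}\label{s:prelim}

\subsection{Complete pencils}\label{ss:pencils}
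Let $S\to\PP^2$ be the blow-up of the points which lie on at least three lines of $\cA$. Denote the exceptional curves by $E_p$, the class of a line by $L$, and strict transforms by a tilde. The divisor $B=S\setminus U$ has simple normal crossings.

\begin{dfn}[Complete pencil]
A \emph{complete pencil} on $\cA$ is a surjective morphism $f:S\to\PP^1$ with connected fibers, each of which is either contained in $B$, or supported on a smooth curve meeting $B$ transversally at smooth points of $B$.
\end{dfn}

\begin{lemma}\label{lem:multinet}
A complete multinet of degree $d\geq 2$ defines a complete pencil on the arrangement formed by its lines.
\end{lemma}

\begin{proof}
We need to check that the smooth fibers are transversal to $E_p$ for every base point $p$ (cf.~\cite[Proposition 4.8]{FY}). Take three of the unions of lines, with equations satisfying $Q_1+Q_2+Q_3=0$. In affine coordinates centered at $p$, write $Q_i=A_i(1+l_i+\cdots)$, where the $l_i$ are linear and the $A_i$ are pairwise coprime forms of the same degree $n$. If $n=1$, then $E_p$ is a section. Otherwise, the relations $\sum A_i=\sum A_il_i=0$ give $A_1(l_1-l_3)=A_2(l_3-l_2)$, so $l_1=l_2=l_3$. Hence $Q_1/Q_2$ agrees with $A_1/A_2$ to first order along $E_p$. Outside the given fibers, a critical point of $f|_{E_p}$ would therefore be a critical point of $f$.
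\end{proof}

Let us fix notation for a complete pencil $f$. Write the class of a fiber as $dL-\sum n_pE_p$, and let $X=\{p\mid n_p>0\}$. Then $\sum n_p^2=d^2$. The fibers project to a pencil of plane curves of degree $d$, with base locus $X$ and irreducible generic member. At $p\in X$ all the members have multiplicity $n_p$, and no two of them have a common tangent.

A line of $\cA$ is \emph{vertical} if it is a component of a member, and \emph{horizontal} otherwise. Let $\cV$ be the set of vertical lines, let $N=|\cV|$, and let the \emph{weight} $m_H$ of $H\in\cV$ be its multiplicity in its member. The $k$ fibers contained in $B$ divide $\cV$ into $k$ \emph{classes}. Every node of $B$ lies on one of these fibers. Consequently, every line of $\cA$ through a point of $X$ is vertical, and every intersection point of $\cA$ lies on a vertical line.

\begin{rem}\label{rem:linear}
If $X=\{p\}$, then $n_p=d$, so the members are unions of lines through $p$ and $d=1$. In that case $\cA$ is supersolvable. From now on we assume that $d\geq2$, so that $|X|\geq2$ and $n_p<d$ for all $p$.
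\end{rem}

For any point $p\in\PP^2$, let $h_p$ be the number of vertical lines through it. Let $Y$ be the set of intersection points of $\cV$ which are not in $X$. Two vertical lines are \emph{neighbors} if they meet at a point of $Y$. Since the fibers are connected, the classes are the connected components of the graph defined by this relation. Let $b_H=|X\cap H|$, let the $\mu_j$ be the multiplicities of the multiple fibers not contained in $B$, and set
$$
\kappa=k-2+\sum_j\Big(1-\frac1{\mu_j}\Big),\qquad \nu_p=\kappa n_p,\qquad \Delta=\kappa d,\qquad e=N-2-\Delta .
$$

\begin{lemma}\label{lem:num}
The following hold.
\begin{enumerate}
\item\label{n:RH} If $p\in X$, then $h_p=\nu_p+2$. In particular, $\nu_p$ is a positive integer and $\kappa>0$.
\item\label{n:line} If $H\in\cV$, then $\sum_{p\in X\cap H}\nu_p=\Delta$, $b_H\geq2$, and $b_H+\sum_{q\in Y\cap H}(h_q-1)=e+1$.
\item\label{n:sums} $\sum_X\nu_p^2=\Delta^2$ and $\sum_X\nu_p=\Delta(e+2)/2$. Hence $N\leq3\Delta$, with equality only if $\nu_p=1$ for all $p\in X$.
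\item\label{n:mult} Counting also those contained in $B$, the map $f$ has at most two multiple fibers, and their multiplicities are coprime.
\item\label{n:six} If $p\in X$, then $\sum_{H\ni p}m_H\leq6\nu_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $f|_{E_p}$ has degree $n_p$. It has $h_p$ points on the $k$ fibers contained in $B$, it has $n_p/\mu_j$ points on the $j$-th multiple fiber, and it is unramified elsewhere. Thus \eqref{n:RH} is the Riemann--Hurwitz formula.

A vertical line is disjoint from the generic fiber, so $\sum_{p\in X\cap H}n_p=d$, and $b_H\geq2$ because $n_p<d$. Counting the other vertical lines gives $N-1=\sum_{X\cap H}(\nu_p+1)+\sum_{Y\cap H}(h_q-1)$, which completes \eqref{n:line}. Adding the first formula of \eqref{n:line} over $\cV$ yields $\sum_X(\nu_p+2)\nu_p=N\Delta$. Together with $\sum n_p^2=d^2$ and $\nu_p\leq\nu_p^2$, this proves \eqref{n:sums}.

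The trivial group $\pi_1(S)$ surjects onto the orbifold fundamental group of $\PP^1$ defined by all the multiple fibers, and \eqref{n:mult} follows. Since $\kappa>0$, we have $\kappa\geq1/6$ if $k=1$ and $\kappa\geq1/2$ if $k=2$, while $\kappa\geq k-2$ always. Thus $k\leq6\kappa$, and $\sum_{H\ni p}m_H=kn_p\leq 6\nu_p$.
\end{proof}

\subsection{Normal subgroups and maps to curves}

\begin{thm}[{\cite{Ca}, \cite[Theorem 3.2 and Section 2.6]{CE}}]\label{thm:realize}
Let $U'$ be a smooth quasi-projective variety, and let $K$ be a finitely generated normal subgroup of $\pi_1(U')$ with quotient $\FF_s$, $s\geq2$. Then there is a surjective morphism $f':U'\to C'$ to a smooth affine curve, with connected generic fiber $F'$, such that $f'_*$ is an epimorphism with kernel $K$. It is unique up to isomorphism of $C'$, and $K$ is the image of $\pi_1(F')$.
\end{thm}

\begin{thm}[{Bieri \cite[Section 8]{Bi}}]\label{thm:Bieri}
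Let $G$ be a finitely presented group of cohomological dimension at most $2$, and let $K$ be a non-trivial finitely presented normal subgroup of infinite index. Then $K$ is free and $G/K$ is virtually free.
\end{thm}

\subsection{Two facts about configurations}

\begin{thm}[Kempf--Ness, see \cite{dBP}]\label{thm:KN}
Let $\alpha_1,\ldots,\alpha_N$ be non-zero vectors in a complex vector space of dimension $3$. Suppose that every subspace of dimension $i\in\{1,2\}$ contains fewer than $iN/3$ of them. Then there is a Hermitian inner product for which the orthogonal projections onto the lines $\CC\alpha_j$ add up to $\frac N3\,\mathrm{Id}$.
\end{thm}

\begin{rem}[The Hesse configuration]\label{rem:Hesse}
The following is classical (see \cite{AD}). Suppose that twelve lines and nine points are such that each line contains three of the points, and each point lies on four of the lines. Then they are projectively equivalent to $\cH$ and the base points of the Hesse pencil. The remaining intersection points of $\cH$ are twelve double points, the vertices of the four triangles in the pencil. They are also the intersection points of $\cF_3$. A line through two of them belongs to $\cH\cup\cF_3$. Each line of $\cF_3$ contains four of them and no base point.
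\end{rem}

\section{From normal subgroups to complete pencils}\label{s:groups}

\begin{prop}\label{prop:groups}
Suppose that $\cA$ is not supersolvable, and that it satisfies condition \eqref{m:ff} or \eqref{m:fp} of Theorem~\ref{thm:main}. Then $\cA$ carries a complete pencil of degree $d\geq2$.
\end{prop}

\begin{proof}
\emph{Step 1: a finite cover.} We claim that $G$ has normal subgroups $K\subseteq G'$, with $\Gamma=G/G'$ finite, $K\cong\FF_r$ and $G'/K\cong\FF_s$, such that the corresponding cover $U'\to U$ satisfies
\begin{equation}\label{eq:chi}
\chi(U')=(1-r)(1-s).
\end{equation}
Note that the right-hand side is the Euler characteristic of a finite $2$-dimensional classifying space for $G'$. In case \eqref{m:fp}, $U$ is an aspherical affine surface, and the claim follows from Theorem~\ref{thm:Bieri}. In case \eqref{m:ff}, take $G'=G$. The map $H^2(G,\QQ)\to H^2(U,\QQ)$ is injective by Hopf's theorem, and it is surjective because $H^*(U,\QQ)$ is generated in degree one \cite{Br}. This gives \eqref{eq:chi}.

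Now $\chi(U)$ is the beta invariant of $\cA$. By \cite{Cr}, it is positive unless all the lines but one are concurrent, in which case $\cA$ would be supersolvable. Since $G$ is infinite, it follows that $r,s\geq2$.

\emph{Step 2: descent.} Let $f':U'\to C'$ and $F'$ be given by Theorem~\ref{thm:realize}. As in \cite[Section 3]{CE}, the uniqueness of $f'$ and the normality of $K$ in $G$ give an action of $\Gamma$ on $C'$ for which $f'$ is equivariant. Let $\overline\Gamma\subseteq\Aut(C')$ be the image of $\Gamma$, and let $f:U\to C=C'/\overline\Gamma$ be the induced surjection. For $t\in C$, let $\mu_t$ be the ramification index of $C'\to C$ over $t$. It divides the multiplicity of every component of $F_t=f^{-1}(t)$. The generic fiber $F$ of $f$ is connected, and
$$
|\Gamma|\,\chi(F)=|\overline\Gamma|\,\chi(F'),\qquad \chi(C')=|\overline\Gamma|\,\chi^{\mathrm{orb}},\qquad\text{where }\chi^{\mathrm{orb}}=\chi(C)-\sum_t\Big(1-\frac1{\mu_t}\Big).
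$$
The free group $\pi_1(F')$ surjects onto $K$, so $\chi(F')\leq1-r$. Since $\chi(C')=1-s<0$, equation \eqref{eq:chi} gives $\chi(U)\leq\chi(F)\chi^{\mathrm{orb}}$. By additivity of the Euler characteristic, this says that
\begin{equation}\label{eq:defect}
\sum_{t\in C}\Big(\chi(F_t)-\frac{\chi(F)}{\mu_t}\Big)\leq0 .
\end{equation}

\emph{Step 3: extension to $S$.} Near a point of $B$, choose coordinates in a bidisc such that $B\subseteq\{uv=0\}$. For a suitable $n$, the map $(u,v)\mapsto(u^n,v^n)$ lifts to a map from the product of two punctured discs to $U'$. The curve $C'$ is hyperbolic. By the big Picard theorem in several variables \cite[Section 6.3]{Ko}, the composition of this lift with $f'$ extends to a holomorphic map from the bidisc to the compactification of $C'$. Hence $f$ has no points of indeterminacy on $S$. As $S$ is rational, we obtain a morphism $f:S\to\PP^1$ with connected fibers. Its fibers over $\PP^1\setminus C$ are contained in $B$.

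\emph{Step 4: completeness.} Let $D=K_S+B$. Every line of $\cA$ contains at least three intersection points, since otherwise $\cA$ would be supersolvable. By adjunction, $D$ has positive degree on every component of $B$. It has non-negative degree on all other curves, because the logarithmic $2$-form with poles along a triangle of $\cA$ has no zeros in $U$.

Let $\overline F_t$ be the fiber of $S\to\PP^1$ over $t\in C$, and let $W$ be the reduced closure of $F_t$. Recall that $\chi(W)$ is $-(K_S+W)\cdot W$ plus the sum of the Milnor numbers of $W$, and that $W^2\leq0$ by Zariski's lemma. Since $\overline F_t-\mu_tW$ is effective,
$$
\chi(F_t)=\chi(W)-|W\cap B|\ \geq\ -D\cdot W\ \geq\ -\frac{D\cdot\overline F_t}{\mu_t}=\frac{\chi(F)}{\mu_t}.
$$
By \eqref{eq:defect}, both inequalities are equalities. The first equality implies that $W$ is smooth and that $|W\cap B|=W\cdot B$. The second implies that $\overline F_t$ contains no component of $B$. Thus $f$ is a complete pencil, and $d\geq2$ by Remark~\ref{rem:linear}.
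\end{proof}

\section{The inflection curve of a complete pencil}\label{s:inflection}

In this section and the next, $f$ is a complete pencil of degree $d\geq2$, with the notation of Section~\ref{ss:pencils}. The letter $H$ always denotes a vertical line.

\subsection{A vector field and a self-map of the plane}
Let $Q,Q'$ be a basis of the pencil, and let the $g_j^{\mu_j}$ be the members which correspond to multiple fibers not contained in $B$. Set
$$
\Psi=\prod_{H\in\cV}\alpha_H^{m_H-1}\prod_jg_j^{\mu_j-1},\qquad \theta=\frac{\nabla Q\times\nabla Q'}{\Psi}.
$$
A change of basis multiplies $\theta$ by a constant. Taking each non-reduced member in turn as $Q$, we see that $\theta=(\theta_1,\theta_2,\theta_3)$ is a polynomial vector field on $\CC^3$. Since $\deg\Psi=(\kappa+2)d-N$, its degree is $e$. It annihilates every member of the pencil, and so $\alpha_H$ divides $\theta(\alpha_H)$. The foliation that $\theta$ induces on $\PP^2$ is the one defined by the form $(Q'\,dQ-Q\,dQ')/\Psi$.

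\begin{lemma}\label{lem:local}
The foliation is regular outside $X\cup Y$. Moreover:
\begin{enumerate}
\item\label{l:X} At $p\in X$, the vector $\theta(p)$ is a non-zero multiple of $p$, and the Milnor number of the foliation is $1$.
\item\label{l:Y} At $q=[0:0:1]\in Y$, all the $\theta_i$ vanish to order at least $h_q-1$. The terms of degree $h_q-1$ of $\theta_1$ and $\theta_2$ are coprime forms in $x,y$, and the Milnor number is $(h_q-1)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a point outside $X$, choose the basis so that $Q$ vanishes and $Q'$ does not. If the point is not in $Y$, then up to units $Q=g^m$ and $\Psi=g^{m-1}$, where $g=0$ is smooth. Hence $(Q'\,dQ-Q\,dQ')/\Psi$ does not vanish there.

At $q\in Y$, up to units, $Q$ is $A=\prod_{H\ni q}\alpha_H^{m_H}$ and $\Psi$ is $\gcd(A_x,A_y)$. Let $A_1,A_2$ be the quotients of $A_x,A_y$ by this common divisor, which are coprime forms of degree $h_q-1$. The initial term of $\theta$ is a non-zero multiple of $(A_1,A_2,0)\times\nabla Q'(q)$. By Euler's formula $Q'_z(q)\neq0$, and \eqref{l:Y} follows.

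Finally, let $p=[0:0:1]\in X$. The tangent cones of $Q$ and $Q'$ are coprime forms of degree $n_p$, so their Jacobian $J$ is a non-zero form of degree $2n_p-2$. It is the initial form of $\Psi\theta_3=Q_xQ'_y-Q_yQ'_x$. On the other hand, $\mult_p\Psi=(\kappa+2)n_p-h_p=2n_p-2$ by Lemma~\ref{lem:num}\eqref{n:RH}. Hence $\theta_3(p)\neq0$, and the initial form of $\Psi$ is proportional to $J$. In the chart $z=1$, the initial term of $Q'\,dQ-Q\,dQ'$ is a non-zero multiple of $J\,(x\,dy-y\,dx)$. Thus the foliation has a radial singularity at $p$, which proves \eqref{l:X}.
\end{proof}

\begin{lemma}\label{lem:count}
Let $\rho=3e-N=2e-2-\Delta$. Then
$$
|X|+\sum_{q\in Y}(h_q-1)^2=e^2+e+1\qquad\text{and}\qquad 2\sum_{q\in Y}(h_q-1)(h_q-2)=e\rho .
$$
\end{lemma}

\begin{proof}
The first equality is Darboux's formula for the sum of the Milnor numbers of a foliation of degree $e$ (see \cite[Chapter 2]{Bru}). Adding the last formula of Lemma~\ref{lem:num}\eqref{n:line} over $\cV$, we get
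$$
N(e+1)=\sum_Xh_p+\sum_Yh_q(h_q-1)=\frac{\Delta(e+2)}2+2|X|+\sum_Yh_q(h_q-1).
$$
Subtracting this from twice the first equality gives $\sum_Y(h_q-1)(h_q-2)=e^2-e-\Delta e/2$.
\end{proof}

Let $\Sigma\to\PP^2$ be the blow-up of $Y$. In the rest of this section, exceptional curves and strict transforms are taken in $\Sigma$. By Lemma~\ref{lem:local}, the components of $\theta$ define a morphism
$$
\Theta=[\theta_1:\theta_2:\theta_3]:\Sigma\to\PP^2,\qquad M:=\Theta^*L\equiv eL-\sum_{q\in Y}(h_q-1)E_q .
$$
It fixes each point of $X$, and $\Theta(\widetilde H)\subseteq H$ for all $H\in\cV$.

Let $\xi=(x,y,z)$, and let $I=\det(\xi,\theta\xi,\theta^2\xi)$, where $\theta$ acts as a derivation on each coordinate. This form of degree $3e$ defines the inflection divisor of the foliation \cite{Pe}. Near a point where the leaves are the solutions of $y'=\varphi(x,y)$, it equals $y''=\varphi_x+\varphi\varphi_y$ up to a unit. As the generic member is not a line, $I\neq0$. Taking $\alpha_H$ as one of the coordinates shows that $\alpha_H$ divides $I$. The \emph{inflection curve} of the pencil is the divisor $R$ defined by $I/\prod_{H\in\cV}\alpha_H$. Its degree is $\rho$. In particular $\rho\geq0$, and so $e\geq2$.

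\begin{prop}\label{prop:contract}
The morphism $\Theta$ contracts every component of $\widetilde R$. No vertical line is a component of $R$, and $\mult_qR=2h_q-4$ for all $q\in Y$.
\end{prop}

\begin{proof}
At $q\in Y$, the vectors $\theta\xi$ and $\theta^2\xi$ vanish to orders at least $h_q-1$ and $2h_q-3$. Hence $\mult_qR\geq(3h_q-4)-h_q$. By Lemma~\ref{lem:count},
$$
M\cdot\widetilde R=e\rho-\sum_Y(h_q-1)\mult_qR\leq e\rho-2\sum_Y(h_q-1)(h_q-2)=0 .
$$
Since $M$ is nef, equality holds and $M$ has degree zero on each component of $\widetilde R$. Finally, $M\cdot\widetilde H=b_H-1>0$ by Lemma~\ref{lem:num}\eqref{n:line}.
\end{proof}

\subsection{Pencils with $\rho>0$}
Let $T=\Theta(\widetilde R)$, a finite set, and write $R=\sum_{w\in T}R_w$, where $\widetilde R_w$ is contracted to $w$. The following are immediate from the properties of $\theta$ and $\Theta$.
\begin{itemize}
\item[(a)] $\widetilde R_w$ is disjoint from $\widetilde R_{w'}$ for $w'\neq w$, and from $\widetilde H$ if $w\notin H$.
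\item[(b)] $R_w\cap X\subseteq\{w\}$.
\item[(c)] For every member $Q$ of the pencil, $w\cdot\nabla Q$ vanishes on the support of $R_w$.
\end{itemize}
We compare $R_w$ with the polar curve $P_w$ of degree $e+1$ defined by $\det(w,\xi,\theta)$. Note that $P_w$ contains every vertical line through $w$.

\begin{lemma}\label{lem:polar}
Let $w\in T$.
\begin{enumerate}
\item\label{p:order} A component $Z$ of multiplicity $r$ in $R_w$ has multiplicity $r+1$ in $P_w$.
\item\label{p:mult} If $q\in Y\cap R_w$, then $q\neq w$ and $\mult_qR_w\leq h_q-2$. If equality holds, then the support of $R_w$ is smooth at $q$, and no vertical line joins $q$ and $w$.
\item\label{p:two} If $q\in Y$ and $h_q\geq3$, then $T\setminus\{q\}$ has at least two points.
\end{enumerate}
\end{lemma}

\begin{proof}
First, $Z$ is not a line through $w$. Otherwise it would be invariant by the foliation, and hence a component of a member. Not being in $\cV$, it would be the whole support of that member, and $d$ would divide every $n_p$, contrary to Remark~\ref{rem:linear}.

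Take $w=[1:0:0]$, and work in the chart $z=1$ at a generic point of $Z$. There $\partial_x$ is tangent to the foliation and transversal to $Z$. Write the foliation as $y'=\varphi$. Then $P_w$ is given by $\varphi$, which vanishes along $Z$ to some order $j\geq1$. Hence $\varphi_x+\varphi\varphi_y$ vanishes to order exactly $j-1$, which proves \eqref{p:order}.

Let $q\in Y\cap R_w$. Some member $Q'$ does not vanish at $q$, so $q\cdot\nabla Q'(q)\neq0$, and $q\neq w$ by (c). Lemma~\ref{lem:local}\eqref{l:Y} now gives $\mult_qP_w=h_q-1$. Since $P_w\geq R_w+(R_w)_{\mathrm{red}}+\sum_{H\ni w}H$, part \eqref{p:mult} follows. Part \eqref{p:two} is a consequence of \eqref{p:mult} and of $\mult_qR=2h_q-4$.
\end{proof}

\begin{lemma}\label{lem:large}
Let $w\in T$, and let $Z$ be a component of $R_w$ whose multiplicity $r$ in $R_w$ is maximal. If $\delta=\deg Z$, then
$$
h_w\geq1+\frac{r+1}{r+2}\,\Delta\geq1+\frac{2\Delta}3\qquad\text{and}\qquad\sum_{q\in Y}\mult_qZ\leq\Big(1+\frac\Delta3\Big)\delta .
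$$
\end{lemma}

\begin{proof}
Let $V=\sum_{H\in\cV}\widetilde H$ and $\iota=V\cdot\widetilde Z$. By (a), only the lines through $w$ contribute to $\iota$, so $\iota\leq h_w\delta$. Proposition~\ref{prop:contract} gives the relations
$$
V\equiv M+(\Delta+2)L-\sum_YE_q,\qquad \widetilde R+2V\equiv4M+(\Delta+2)L .
$$
Since $M\cdot\widetilde Z=0$, we obtain
\begin{equation}\label{eq:Z}
\sum_Y\mult_qZ=(\Delta+2)\delta-\iota,\qquad \widetilde R\cdot\widetilde Z=(\Delta+2)\delta-2\iota .
\end{equation}
Write $R_w=\sum r_iZ_i$. The total transform of $P_w$ minus $\sum(h_q-1)E_q$ is an effective divisor in the class $M+L$. By Lemma~\ref{lem:polar}\eqref{p:order}, it is the sum of $\sum_{H\ni w}\widetilde H$, of $\sum(r_i+1)\widetilde Z_i$, and of an effective divisor not containing $\widetilde Z$. Moreover $r_i+1\geq\frac{r+1}rr_i$, with equality when $Z_i=Z$. Intersecting with $\widetilde Z$ and using (a) and \eqref{eq:Z},
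$$
\delta\ \geq\ \iota+\frac{r+1}r\,\widetilde R\cdot\widetilde Z=\iota+\frac{r+1}r\big((\Delta+2)\delta-2\iota\big).
$$
Hence $\iota\geq\big(1+\frac{r+1}{r+2}\Delta\big)\delta$. Both statements follow, the second one by \eqref{eq:Z}.
\end{proof}

\begin{prop}\label{prop:Fermat}
If $\rho>0$, then $f$ is projectively equivalent to a Fermat pencil.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:num}\eqref{n:sums} we have $e\leq2\Delta-2$, so $0<\rho\leq3\Delta-6$ and $\Delta\geq3$. Let us prove that
\begin{itemize}
\item[$(*)$] $N=3\Delta$, and there are three points of $Y$, each on $\Delta$ vertical lines, no two of which are joined by a vertical line.
\end{itemize}

Suppose that $\Delta=3$. Then $e\in\{3,4\}$, and $e\rho$ is even by Lemma~\ref{lem:count}, so $e=4$, $\rho=3$ and $N=9$. Thus all the $\nu_p$ equal $1$, and every $H$ satisfies $b_H=3$ and $\sum_{Y\cap H}(h_q-1)=2$. As $\sum_Y(h_q-1)(h_q-2)=6$, statement $(*)$ holds.

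Suppose now that $\Delta\geq4$. For each $w\in T$, choose a component $Z_w$ of $R_w$ of maximal multiplicity $r_w$. We claim that $Z_w$ passes through every $w'\in T\setminus\{w\}$. At least $h_{w'}-1\geq2\Delta/3$ vertical lines contain $w'$ but not $w$. By (a), each of them satisfies $\sum_{q\in Y\cap H}\mult_qZ_w=\deg Z_w$. If $w'\notin Z_w$, adding these equalities and using Lemma~\ref{lem:large} gives $2\Delta/3\leq1+\Delta/3$, a contradiction.

By Lemma~\ref{lem:count}, some $q\in Y$ has $h_q\geq3$, so $|T|\geq2$ by Lemma~\ref{lem:polar}\eqref{p:two}. Each $w'\in T$ has $h_{w'}\geq3$ by Lemma~\ref{lem:large}, and it is not in $X$ by the claim and (b). Hence $T\subseteq Y$, and Lemma~\ref{lem:polar}\eqref{p:two} now gives $|T|\geq3$. Let $Q'$ be a member which does not vanish at $w'\in T$. By the claim and (c), the line $\{w\mid w\cdot\nabla Q'(w')=0\}$ contains $T\setminus\{w'\}$. By Euler's formula, it does not contain $w'$. If $|T|\geq4$, the lines attached in this way to two points of $T$ would share two points, and so coincide. This is impossible, since each contains the point that the other misses. Thus $|T|=3$.

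Since $\mult_{w'}R=2h_{w'}-4$, equality holds in Lemma~\ref{lem:polar}\eqref{p:mult} for $q=w'$ and for both points $w\in T\setminus\{w'\}$. So no vertical line joins two points of $T$, and $r_w=h_{w'}-2$ whenever $w\neq w'$. Consequently the three numbers $h_w$ have a common value $h$, and $r_w=h-2$. Lemma~\ref{lem:large} reads $h-1\geq(h-1)\Delta/h$, that is, $h\geq\Delta$. Then $3\Delta\geq N\geq3h\geq3\Delta$, and $(*)$ is proved.

By $(*)$ and Lemma~\ref{lem:num}, all the $\nu_p$ equal $1$, and each $H$ has $b_H=\Delta$ and $\sum_{Y\cap H}(h_q-1)=\Delta-1$. Hence $Y$ consists of the three points in $(*)$, and the classes are the three sets of lines through them. So $k=3$ and $\kappa\geq1$, and $\nu_p=1$ forces $\kappa=n_p=1$. We obtain a relation $Q_1+Q_2+Q_3=0$ between three reduced cones of degree $d=\Delta\geq3$ with distinct vertices.

If the vertices were collinear, the relation could be written as $Q_1(x,z)+Q_2(y,z)+Q_3(x+y,z)=0$. Applying $\partial_x\partial_y$ would show that $z^{d-1}$ divides $Q_3$, which is reduced. So the relation can be written as $Q_1(y,z)+Q_2(x,z)+Q_3(x,y)=0$. Only the monomials $x^d,y^d,z^d$ can occur in it, and rescaling the coordinates gives the Fermat pencil.
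\end{proof}

\section{Complete pencils with $\rho=0$}\label{s:convex}

Assume that $\rho=0$. By Lemma~\ref{lem:count}, all the points of $Y$ are double points. Let $c_H$ be the number of neighbors of $H$. Lemmas~\ref{lem:num} and~\ref{lem:count} become
\begin{equation}\label{eq:convex}
\begin{gathered}
N=3e,\qquad \Delta=2e-2,\qquad b_H+c_H=e+1,\qquad |X|+|Y|=e^2+e+1,\\
\sum_X\nu_p=(e-1)(e+2),\qquad\sum_X\nu_p^2=4(e-1)^2 .
\end{gathered}
\end{equation}
Thus each of the $3e$ vertical lines contains $e+1$ intersection points of $\cV$. This is Hirzebruch's property, which is known to hold for all reduced convex foliations (see \cite{BM}). Every point $p$ is missed by some vertical line, so $h_p\leq e+1$.

Adding up the weights of the other lines in the class of $H$ gives $d-m_H$. Those which meet $H$ in $X$ contribute $\sum_{X\cap H}(n_p-m_H)=d-b_Hm_H$. Therefore
\begin{equation}\label{eq:balance}
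\sum_{H'\text{ neighbor of }H}m_{H'}=m_H(b_H-1)=m_H(e-c_H).
\end{equation}
In particular, every vertical line has a neighbor.

\subsection{Poles}
The following lemma is a case of equality in \cite{dBP}. We include their argument, which is short.

\begin{lemma}\label{lem:metric}
There is a Hermitian inner product on the space of linear forms such that, if the $\alpha_H$ have norm $1$, then $\sum_{H\in\cV}|\langle\beta,\alpha_H\rangle|^2=e\|\beta\|^2$ for all $\beta$, and the equations of two neighbors are orthogonal.
\end{lemma}

\begin{proof}
Since $1<e$ and $h_p\leq e+1<2e$, Theorem~\ref{thm:KN} gives an inner product for which the projections $\Pi_H$ onto $\CC\alpha_H$ add up to $e\,\mathrm{Id}$. For $p\in X\cup Y$, the self-adjoint operator $\Pi_p=\sum_{H\ni p}\Pi_H$ has rank $2$ and trace $h_p$, so $\tr\Pi_p^2\geq h_p^2/2$. Using $\sum h_p(h_p-1)=N(N-1)$ and $\sum h_p=N(e+1)$, we find
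$$
3e^2=\tr\Big(\sum_H\Pi_H\Big)^2=N+\sum_p(\tr\Pi_p^2-h_p)\geq N+\sum_p\Big(\frac{h_p^2}2-h_p\Big)=3e^2 .
$$
Hence $\tr\Pi_p^2=h_p^2/2$ for all $p$. At a double point $H\cap H'$, this says that $2+2|\langle\alpha_H,\alpha_{H'}\rangle|^2=2$.
\end{proof}

The \emph{pole} $H^*$ of $H$ is the common zero of the linear forms orthogonal to $\alpha_H$. Distinct lines have distinct poles, $H^*\notin H$, and $H^*\in H'$ if and only if $H'^*\in H$. By Lemma~\ref{lem:metric}, \emph{all the neighbors of $H$ pass through $H^*$}. We call $H$ a \emph{leaf} if $c_H=1$.

\subsection{Pencils with a leaf}

\begin{prop}\label{prop:leaf}
If $\rho=0$ and there is a leaf, then $f$ is projectively equivalent to the Fermat pencil of degree $2$ or to a monomial pencil.
\end{prop}

\begin{proof}
Let $a=e-1$. By \eqref{eq:balance}, the neighbor of a leaf of weight $m$ has weight $am$. Call a class a \emph{star} if it consists of one line, its center, and of leaves which are neighbors of the center. We first show that there is a star.

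Let $H_0$ be the neighbor of a leaf, so that its weight $m_0$ is at least $a$. If $H_0$ is also a leaf, its class is a star. Otherwise, $o=H_0^*$ lies on at least two neighbors of $H_0$, one of which is a leaf. Hence $o\in X$. Let
$$j=e+1-h_o=a-\nu_o\geq0,$$
and call a point \emph{remote} if it does not lie on any vertical line through $o$. Each vertical line which misses $o$ contains exactly $j$ remote intersection points. By \eqref{eq:convex} and Lemma~\ref{lem:num}\eqref{n:line}, the sum of $\nu_p$ over the remote points of $X$ is
$$
a(a+3)-\nu_o-h_o(2a-\nu_o)=j(j-1).
$$

Let us show that $j=0$, arguing by contradiction. No point of $Y\cap H_0$ is remote. So $X\cap H_0$ consists of $j\geq 1$ remote points and of $s\geq0$ other points. We have
\begin{equation}\label{eq:three}
2a\leq j(j-1)+sa,\qquad a\leq5j-6,\qquad (j+s-1)a+s\leq6(a-j).
\end{equation}
The first inequality holds because $\sum_{X\cap H_0}\nu_p=2a$ and every $\nu_p$ is at most $a$. For the second, some remote point $p\in H_0$ has $\nu_p\leq j-1$, and Lemma~\ref{lem:num}\eqref{n:six} gives $m_0+\nu_p+1\leq6\nu_p$. The third is Lemma~\ref{lem:num}\eqref{n:six} at $o$. Indeed, the lines through $o$ are the neighbors of $H_0$, of total weight $m_0(j+s-1)$, and $s$ other lines. Now \eqref{eq:three} implies that $j\geq2$, and it has no solutions:
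\begin{itemize}
\item If $s=0$, then $(7-j)a\geq6j$ and $2a\leq j(j-1)$, so $(7-j)(j-1)\geq12$, which is false.
\item If $s=1$, then $(6-j)a>6j$ and $a\leq j(j-1)$, so $(6-j)(j-1)>6$, which is false for integers.
\item If $s\geq2$, then $(5-j)a\geq6j+2$. Thus $j\in\{2,3,4\}$ and $(5-j)(5j-6)\geq6j+2$, which is false in all three cases.
\end{itemize}

Hence $j=0$, and no intersection point is remote. Let $H_1$ be a vertical line joining $o$ to a point of $X\cap H_0$, and let $H$ be a neighbor of $H_1$. Then $o\notin H$ and $H\neq H_0$. Every neighbor of $H$ meets $H$ at a double point which is not remote, so it passes through $o$. It also passes through $H^*\neq o$. Thus $H$ is a leaf, and the class of $H_1$ is a star.

Consider a star with center $H_1$. Its leaves have a common weight $m$, and $H_1$ has weight $am$. Equation \eqref{eq:balance} for $H_1$ shows that there are $a$ leaves. Hence $d=2am$ and $\kappa=\Delta/d=1/m$, and the corresponding fiber of $f$ is divisible by $m$. We now apply Lemma~\ref{lem:num}\eqref{n:mult}. If $k=1$, there are two multiple fibers outside $B$ and $\kappa<1$, so the star gives a third one. If $k=2$, then either $\kappa\geq7/6$, or $1/m=1-1/\mu_1$ and $m=\mu_1=2$. All of these are impossible. So $k\geq3$, and then $k=3$, $\kappa=m=1$ and $d=2a$.

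If $a=1$, we have a pencil of conics with four base points, which is the Fermat pencil. Let $a\geq2$. The point $H_1^*$ lies on the $a$ leaves, so it is a point $p\in X$ with $n_p=a$ and $h_p=a+2$. The two remaining lines through it belong to the two other classes, and both have weight $a$. Choose coordinates in which $H_1$ is $x=0$, and these lines are $y=0$ and $z=0$. Then $[0:0:1]$ and $[0:1:0]$ are base points with $n_p=a$, because $H_1$ is the only line of the star through them. It follows that the three classes have equations
$$
x^aA_1(y,z),\qquad y^aA_2(x,z),\qquad z^aA_3(x,y),\qquad \deg A_i=a,
$$
which we can scale so that their sum is zero. The only monomials which can occur in two of them are $(xy)^a$, $(yz)^a$ and $(xz)^a$. All three do occur, since the pencil has no fixed component. Rescaling the coordinates gives the monomial pencil.
\end{proof}

\subsection{Pencils without leaves}

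\begin{prop}\label{prop:noleaf}
Suppose that $\rho=0$ and that there are no leaves. Then, up to projective equivalence, either $f$ is the Hesse pencil, or $\cV=\cH\cup\cF_3$. In the second case $k=1$, $e=7$, $d=72$, $\{\mu_1,\mu_2\}=\{2,3\}$, and the lines of $\cH$ and $\cF_3$ have weights $3$ and $4$ respectively.
\end{prop}

\begin{proof}
Since $b_H,c_H\geq2$, we have $e\geq3$. Suppose first that $e=4$. Then $|Y|\geq N=12$, so $|X|\leq9$ and $\sum_X(\nu_p-2)^2=4|X|-36\leq0$ by \eqref{eq:convex}. Hence $X$ consists of nine quadruple points, three on each line. By Remark~\ref{rem:Hesse}, $\cV=\cH$ and the classes are the four triangles. Then $\kappa\geq2$, so $n_p=1$ for all $p$, and $f$ is the Hesse pencil.

From now on, $e\neq4$. Every pole is an intersection point of $\cV$. Suppose that $H^*\in Y$. Then $H$ has exactly two neighbors, which are neighbors of each other, and whose poles are therefore in $Y$ as well. These three lines form a class, and adding their equations \eqref{eq:balance} gives $e=4$. Thus all the poles lie in $X$, and
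\begin{equation}\label{eq:pole}
n_{H^*}\geq m_H(b_H-1),\qquad c_H\leq h_{H^*}\leq b_H .
\end{equation}
The last inequality holds because the poles of the lines through $H^*$ are distinct points of $X\cap H$. Adding the first inequality over $\cV$,
$$
\frac{d(e+2)}2=\sum_Xn_p\geq\sum_Hm_H(b_H-1)=k\sum_Xn_p-kd=\frac{kde}2 .
$$
Hence $k=1$. By Lemma~\ref{lem:num}\eqref{n:mult}, $\kappa=1-\frac1{\mu_1}-\frac1{\mu_2}$ with $\mu_1,\mu_2$ coprime, and the weights have no common factor. Every $n_p$ is divisible by $\mu_1\mu_2$, so every $\nu_p$ is divisible by the odd number $\lambda=\mu_1\mu_2-\mu_1-\mu_2$.

By \eqref{eq:pole}, every line has $c_H\leq(e+1)/2$. By \eqref{eq:balance}, a line of maximal weight has $c_H\geq e/2$, with equality only if all its neighbors have maximal weight. If $e$ is even, it follows by connectedness that all the weights are equal, and so they are $1$. Then $n_p=h_p=\kappa n_p+2$, that is, $n_p/\mu_1+n_p/\mu_2=2$. This contradicts $n_p\geq\mu_1\mu_2$.

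Hence $e$ is odd. Call $H$ \emph{full} if $c_H=b_H=(e+1)/2$. Lines of maximal weight are full. Let $H$ be full. By \eqref{eq:pole}, the lines orthogonal to $H$ are exactly its neighbors, and $X\cap H$ is the set of their poles. Therefore
\begin{equation}\label{eq:full}
\nu_{H^*}=\frac{e-3}2,\qquad n_{H^*}=\sum_{H'}m_{H'}=m_H\,\frac{e-1}2,\qquad\sum_{H'}\nu_{H'^*}=2e-2,
\end{equation}
where $H'$ runs over the neighbors of $H$. So $\lambda$ divides $(e-3)/2$ and $2e-2$, and hence it divides $4$. Thus $\lambda=1$, $\{\mu_1,\mu_2\}=\{2,3\}$ and $n_p=6\nu_p$. Now \eqref{eq:full} gives $m_H=6-12/(e-1)$, so $e\in\{5,7,13\}$. By \eqref{eq:pole}, each neighbor satisfies
$$
m_{H'}\,\frac{e-1}{12}\leq\nu_{H'^*}\leq b_{H'}-2\leq e-3 .
$$
Adding over the neighbors, $(e-3)(e-1)/4\leq2e-2\leq(e+1)(e-3)/2$. This excludes $13$ and $5$.

So $e=7$. The full lines have weight $4$ and $\nu_{H^*}=2$, and all the other lines have weight at most $3$. Let us describe the latter.
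\begin{itemize}
\item If $c_H=2$, then $5m_H\leq8$ by \eqref{eq:balance}, so $m_H=1$. Also $\nu_{H^*}\leq4$ by \eqref{eq:pole}.
\item If $c_H=3$, then $H^*$ lies on the three neighbors, of total weight $4m_H$, and on $i\leq2$ other lines. These are not full, as they are orthogonal to $H$ without being neighbors of $H$. Their total weight, $6(i+1)-4m_H$, is therefore between $i$ and $3i$. The only solution is $i=2$ and $m_H=3$. Thus $\nu_{H^*}=3$, the three neighbors are full, and the two other lines through $H^*$ have weight $3$.
\end{itemize}
In every case $m_H+\nu_{H^*}\leq6$, and the inequality is strict if $c_H=2$. By \eqref{eq:full}, both $m_{H'}$ and $\nu_{H'^*}$ add up to $12$ over the four neighbors of a full line. Hence these neighbors all have $c_{H'}\geq3$, and then they all have weight $3$.

By connectedness, the $21$ lines are $9$ full lines and $12$ lines of weight $3$, and $d=72$. The lines of weight $3$ and the poles of the full lines satisfy the hypothesis of Remark~\ref{rem:Hesse}, so we may assume that the former are the lines of $\cH$. A full line contains the poles of its four neighbors, which are double points of $\cH$. Hence the full lines are those of $\cF_3$.
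\end{proof}

\section{Proofs of the main theorems}\label{s:main}

Since $\rho\geq0$, Propositions~\ref{prop:Fermat}, \ref{prop:leaf} and~\ref{prop:noleaf} prove the following.

\begin{thm}\label{thm:pencils}
Up to projective equivalence, a complete pencil of degree $d\geq2$ on a line arrangement is either one of the pencils in Figure~\ref{fig:table}, or a pencil of degree $72$ with $k=1$, $\cV=\cH\cup\cF_3$, and multiple fibers of multiplicities $2$ and $3$.
\end{thm}

\begin{rem}
There is at most one pencil of the last kind, because the weights determine one of its fibers, and the pencil is the complete linear system of that fiber on $S$. It is the pencil tangent to the foliation of degree $7$ which Mar\'in and Pereira \cite{MP} attach to the Hessian group.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:multinets}]
Apply Lemma~\ref{lem:multinet} and Theorem~\ref{thm:pencils}, noting that $k\geq3$.
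\end{proof}

It remains to find the horizontal lines.

\begin{lemma}\label{lem:horizontal}
The horizontal lines of a complete pencil from Figure~\ref{fig:table} belong to the last column of the table, and the pencil of degree $72$ has none. Conversely, adding any set of lines from the last column to the support gives a fibered arrangement.
\end{lemma}

\begin{proof}
A horizontal line $\ell$ misses $X$, so $f|_\ell$ has degree $d$. As in Lemma~\ref{lem:num}\eqref{n:RH}, the Riemann--Hurwitz formula shows that $\ell$ meets the vertical lines in exactly $\Delta+2=N-e$ points. That is,
\begin{equation}\label{eq:horizontal}
\sum_{q\in Y\cap\ell}(h_q-1)=e .
\end{equation}
We solve this equation in each case.
\begin{itemize}
\item For $\cF_n$, we have $e=2n-2$, and $Y$ consists of the three coordinate points, with $h_q=n$. So $\ell$ is a coordinate line.
\item For $\cM_n$, we have $e=n+1$, and $Y$ consists of double points on $xyz=0$. The line $\ell$ contains at most three of them. So $n=2$, and $\ell$ is one of the lines $x\pm y\pm z=0$.
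\item For $\cH$, we have $e=4$, and $\ell\in\cF_3$ by Remark~\ref{rem:Hesse}.
\item For $\cH\cup\cF_3$, we have $e=7$, so $\ell$ would contain seven double points. Let $\beta$ be an equation of $\ell$ of norm $1$ for the inner product of Lemma~\ref{lem:metric}. The two lines through each of these points are orthogonal, so together they contribute $1$ to $\sum_H|\langle\beta,\alpha_H\rangle|^2=7$. The remaining seven lines would be orthogonal to $\beta$, and hence concurrent. But at most five lines of $\cH\cup\cF_3$ are concurrent.
\end{itemize}

Conversely, the pencils in Figure~\ref{fig:table} are complete multinets \cite[Section 4]{FY}. The lines in the last column miss $X$ and satisfy \eqref{eq:horizontal}. By the Riemann--Hurwitz formula, they are transversal to all the members other than the $k$ unions of lines. Any two of them meet on a vertical line: at a coordinate point, on $xyz=0$, or at a double point of $\cH$, respectively. Hence $f$ is a complete pencil on the enlarged arrangement, and its fibers not contained in $B$ are reduced. By Ehresmann's theorem for the pair $(S,B)$, it fibers $U$ over $\PP^1$ minus $k$ points.
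\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that \eqref{m:fib} holds. The base and the fiber are affine curves, so $U$ is aspherical, and the homotopy exact sequence gives \eqref{m:ff}. Since $b_2(U)>0$, the group $G$ is not free. Hence $r,s\geq1$, and \eqref{m:fp} holds as well.

Suppose that \eqref{m:ff} or \eqref{m:fp} holds, and that $\cA$ is not supersolvable. By Proposition~\ref{prop:groups}, $\cA$ carries a complete pencil of degree $d\geq2$. Theorem~\ref{thm:pencils} describes its vertical lines and Lemma~\ref{lem:horizontal} its horizontal lines, which gives \eqref{m:list}.

Finally, \eqref{m:list} implies \eqref{m:fib} by Lemma~\ref{lem:horizontal} and the fact that supersolvable arrangements are fibered.
\end{proof}

\begin{cor}\label{cor:free}
Every fibered line arrangement is free. Moreover, the conditions of Theorem~\ref{thm:main} depend only on the intersection lattice of $\cA$.
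\end{cor}

\begin{proof}
Supersolvability is a property of the lattice, and it implies freeness \cite{OT}. The supports in Figure~\ref{fig:table} are reflection arrangements, which are free with exponents $(1,e,\Delta+1)$ \cite[Chapter 6]{OT}. Each added line meets the previous ones in $\Delta+2$ points. By the addition theorem \cite[Theorem 4.51]{OT}, adding $i$ of them gives a free arrangement with exponents $(1,e+i,\Delta+1)$.

The arrangements $\cF_n$ and $\cH$ are determined by their lattices up to projective equivalence, by \cite[Proposition 3.3]{Yu} and Remark~\ref{rem:Hesse}. The other arrangements displayed in Theorem~\ref{thm:main}\eqref{m:list} are obtained from these by successively adding lines characterized by the incidence condition \eqref{eq:horizontal}. Hence an arrangement with the same lattice as one in the list is itself in the list.
\end{proof}

\end{document}
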